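\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\Sing{\operatorname{Sing}}

\title{On Zariski openness of the K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
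We prove that the non-K\"ahler fibers of a smooth proper morphism in
Fujiki's class $\cC$ are parameterized by a closed analytic subset of
the base. The same holds for smooth families bimeromorphic to families
of K\"ahler manifolds, and for arbitrary deformations in the large of
K\"ahler manifolds of maximal Albanese dimension. For these families,
this gives the deformation conjecture of Demailly and P\u aun, with
the K\"ahler locus open in the ordinary, rather than the countable,
Zariski topology. The main step is a local finiteness theorem for the
jumps of the K\"ahler cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stability of K\"ahler metrics under small deformations was proved
in a 1960 paper \cite{KS60} by Kodaira and Spencer. Soon afterwards,
Hironaka \cite{Hir62} showed that a smooth limit of K\"ahler manifolds
need not be K\"ahler. Demailly and P\u aun \cite[Conj.~5.1]{DP04}
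conjectured that, as soon as one fiber of a smooth family is K\"ahler,
so are all fibers outside a countable union of proper analytic
subsets. The sharper question, cf.~\cite{Dem07}, is whether the
exceptional set is itself analytic. In other words, is the K\"ahler
condition Zariski open, as ampleness is?

In this paper, we answer the question positively for all families
whose fibers lie in Fujiki's class $\cC$ and whose total space, locally
over the base, is dominated by a complex manifold tamed by a symplectic
form (Theorem~\ref{thm:open}). This covers all smooth morphisms in
class $\cC$, and all families bimeromorphic to families of K\"ahler
manifolds (Corollary~\ref{cor:fujiki}). If one fiber is K\"ahler of
maximal Albanese dimension, then no hypothesis on the other fibers or
on the total space is needed (Theorem~\ref{thm:albanese}). We do not
settle the question for arbitrary families, see
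Remark~\ref{rem:general}.

The earlier results on Zariski openness known to us rely on line
bundles. Koll\'ar \cite{Kol22} treated the projective locus of
Moishezon morphisms, and Liu and Shen \cite{LS26} described the
non-K\"ahler locus by integral classes when $h^{2,0}=0$. For
transcendental classes, the known results allow countably many
exceptions. In a family of K\"ahler manifolds, the K\"ahler cones of
the very general fibers correspond under parallel transport
\cite[Thm.~0.9]{DP04}. If one fiber is K\"ahler with $c_1=0$, then the
K\"ahler locus is dense \cite{LS26}, and smooth limits of such
manifolds lie in class $\cC$ \cite{Li26}.

Our main step is Theorem~\ref{thm:finite}: a compact set of classes
in the generic K\"ahler cone stays K\"ahler outside of a single
analytic subset of the base. It refines \cite[Thm.~0.9]{DP04} even
when all fibers are K\"ahler. To prove it, we trap any subvariety that
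obstructs a class from being K\"ahler in a decreasing chain of
subvarieties of bounded volume. Those form finitely many families.

Section~\ref{sec:tamed} introduces the families that we consider.
Section~\ref{sec:currents} contains the analysis on one manifold. It
consists of quantitative forms of arguments of Demailly \cite{Dem92},
Demailly--P\u aun \cite{DP04} and Chiose \cite{Chi16}. In
Section~\ref{sec:cycles} we make the estimates uniform over cycle
spaces, and in Section~\ref{sec:locus} we prove the theorems.

Complex spaces are reduced and second countable, and analytic subsets
are closed. A \emph{family} is a proper smooth holomorphic map with
connected fibers. A \emph{Hermitian form} is a smooth positive
$(1,1)$-form, and $dd^c=\frac i\pi\partial\bar\partial$.

\section{K\"ahler vs tamed families}\label{sec:tamed}

A family of K\"ahler manifolds need not have a K\"ahler total space,
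even over a small ball, because a K\"ahler class does not stay of type
$(1,1)$. The following weaker structure does exist.

\begin{definition}
A complex manifold $Y$ is \emph{tamed} if it has a closed real
$2$-form $\sigma$ whose $(1,1)$-part is positive. We allow $Y$ to have
components of different dimensions.

A proper holomorphic map $X\to S$ of complex spaces is \emph{of class
$\cT$} if every point of $S$ has a neighborhood $U$ for which there is
a proper surjective holomorphic map $Y\to X_U$ from a tamed manifold.
\end{definition}

Tamed manifolds are also called Hermitian symplectic \cite{ST10}. We
will use the following well-known inequality, cf.~\cite{DiP21}. If
$\sigma=\rho+\kappa+\bar\rho$ is a real $2$-form on a $k$-dimensional
complex manifold, with $\rho$ of type $(2,0)$ and $\kappa\ge0$ of type
$(1,1)$, then
\begin{equation}\label{eq:tame}
 \sigma^k=\sum_j\frac{k!}{j!\,j!\,(k-2j)!}\,
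 \kappa^{k-2j}\wedge\rho^j\wedge\bar\rho^j\ \ge\ \kappa^k .
\end{equation}

\begin{lemma}\label{lem:stable}
Let $X\to S$ be of class $\cT$.
\begin{enumerate}
\item For any holomorphic map $T\to S$ and any analytic subset
$Z\subset X\times_ST$, the map $Z\to T$ is of class $\cT$.
\item If $X'\to X$ is proper, and each irreducible component of $X'$ is
generically finite over its image, then $X'\to S$ is of class $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
A manifold with a projective morphism to a tamed manifold is tamed over
any relatively compact open subset: add the curvature form of a
relatively ample bundle to a large multiple of the pullback of
$\sigma$. Both statements are local on the base, so we can shrink it
freely. Let $Y\to X$ be as in the definition.

For (1), embed $T$ in a ball $B$. The preimage of $Z$ is an analytic
subset of the tamed manifold $Y\times B$, and we take its resolution.
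For (2), Stein factorization and Hironaka's Chow lemma \cite{Hir75}
give a surjection $X''\to X'$ with $X''$ projective over $X$. We take
a resolution of $Y\times_XX''$.
\end{proof}

\begin{example}\label{exa:T}
The following maps are of class $\cT$, and their fibers lie in
class~$\cC$.

(1) A family $\pi\colon X\to S$ of K\"ahler manifolds over a manifold.
Near a fiber $X_0$ with a K\"ahler form $\omega$, take
$\sigma=r^*\omega+N\pi^*\omega_S$. Here $r$ is a smooth retraction onto
$X_0$, $\omega_S$ is a local K\"ahler form on $S$, and $N\gg0$.

(2) A family which, locally on $S$, is bimeromorphic over $S$ to one as
in (1). Apply Lemma~\ref{lem:stable}(2) and its proof to the graph.

(3) A \emph{morphism in class $\cC$} \cite{Fuj78}, i.e.~a map which is,
locally on $S$, the meromorphic image of a proper K\"ahler morphism.
The reason is the same. This includes all Moishezon morphisms, and all
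maps whose source is a compact space in class $\cC$.
\end{example}

For a compact analytic set $V$ of pure dimension $k$ in a manifold with
a Hermitian form $\gamma$, put $\vol V=\int_V\gamma^k$. By Lelong's
inequality, the nonempty such sets contained in a given compact set
have volumes bounded below by some $c>0$. Now let $q$ be a holomorphic
map of Hermitian manifolds with $q^*\gamma\le\kappa$. Integrating along
the fibers of $q$, we get
\begin{equation}\label{eq:image}
 c\,\vol q(W)\le \vol W
\end{equation}
for all irreducible compact analytic sets $W$ in a given compact subset
of the source.

\begin{definition}
The \emph{mass} of a compact Hermitian manifold $(Z,\gamma)$ of
dimension $d$ is
\[
 m(Z,\gamma):=\sup\Big\{\int_Z(\gamma+dd^cu)^d\,:\,
 u\in C^\infty(Z,\R),\ \gamma+dd^cu>0\Big\}.
\]
\end{definition}

This is the upper Monge--Amp\`ere volume of Guedj and Lu \cite{GL22},
who showed that it is finite in class $\cC$. Expanding
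$(2\gamma+dd^cu)^d$ gives, for $0\le p\le d$,
\begin{equation}\label{eq:mixed}
 \int_Z(\gamma+dd^cu)^p\wedge\gamma^{d-p}\le 2^d\,m(Z,\gamma)
 \qquad\text{if $u$ is smooth and }\gamma+dd^cu\ge0 .
\end{equation}
We need a bound which persists as $Z$ degenerates.

\begin{lemma}\label{lem:mass}
Let $g\colon Z\to T$ be a surjective map of class $\cT$ between
connected manifolds, and let $\gamma$ be a Hermitian form on $Z$. Then
$m(Z_\tau,\gamma)$ is bounded as $\tau$ ranges over the regular values
of $g$ in any compact subset of $T$.
\end{lemma}

\begin{proof}
Shrink $T$ to a ball and take $q\colon Y\to Z$ with $(Y,\sigma)$ tamed.
Put $\kappa=\sigma^{1,1}$. After shrinking again and rescaling $\sigma$,
we have $q^*\gamma\le\kappa$, and the constant $c$ above works on all
of $Y$. We keep only the finitely many components $Y^i$ of $Y$ which
dominate a component of $Z$. Let $r_i$ be their relative dimensions
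over $Z$, and let $d=\dim Z-\dim T$.

Suppose first that $\tau$ is also a regular value of each $Y^i\to T$.
Let $\gamma+dd^cu>0$ on $Z_\tau$. By Sard's theorem, Fubini's theorem,
\eqref{eq:tame} and Stokes' theorem,
\begin{align*}
 c\int_{Z_\tau}(\gamma+dd^cu)^d
 &\le\sum_i\int_{Y^i_\tau}q^*(\gamma+dd^cu)^d\wedge\kappa^{r_i}\\
 &\le\sum_i\int_{Y^i_\tau}(2\kappa+dd^cq^*u)^{d+r_i}
 \le\sum_i\int_{Y^i_\tau}(2\sigma)^{d+r_i}.
\end{align*}
These $\tau$ form a connected dense open set, on which the last sum is
constant because $d\sigma=0$. For any other regular value of $g$,
extend $u$ smoothly to the nearby fibers and pass to the limit.
\end{proof}

\section{K\"ahler currents}\label{sec:currents}

We first recall Demailly's regularization theorem. We write
$\nu(\varphi,x)$ for the Lelong number of a quasi-plurisubharmonic
(quasi-psh) function. By Siu's theorem, the sets
$E_c(\varphi)=\{x:\nu(\varphi,x)\ge c\}$ with $c>0$ are proper analytic
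subsets. A quasi-psh function $\psi$ has \emph{analytic singularities}
if it is locally equal to $a\log\sum|f_i|^2+O(1)$, with $a>0$ and $f_i$
holomorphic, and is smooth outside of the set $\Sing\psi$ of its poles.

\begin{theorem}[{\cite[Main Thm.~1.1, Prop.~3.7]{Dem92}}]\label{thm:reg}
Let $(Z,\gamma)$ be a compact Hermitian manifold. Suppose that its
tangent bundle has a metric whose curvature satisfies
\begin{equation}\label{eq:curv}
 \tfrac i{2\pi}\Theta+A\gamma\otimes{\rm id}\ge0
 \quad\text{in the sense of Griffiths,}
\end{equation}
with $A>0$. Let $\theta$ be a smooth closed real $(1,1)$-form, and let
$\varphi$ be quasi-psh with $\theta+dd^c\varphi\ge\eps\gamma$. Then for
all $c,\eta>0$ there is a function $\psi$ with analytic singularities
such that
\[
 \theta+dd^c\psi\ge(\eps-cA-\eta)\gamma,\qquad
 \Sing\psi\subset E_c(\varphi),\qquad
 \nu(\psi,x)\ge\nu(\varphi,x)-c-\eta .
\]
\end{theorem}

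Here the first cited result replaces the Lelong numbers by
$\max(\nu-c,0)$, at the cost of slightly more than $cA\gamma$. The
second makes the singularities analytic, with an arbitrarily small
loss in positivity and in the Lelong numbers.

\begin{definition}
Let $(X,\gamma)$ be a compact Hermitian manifold, and let $\alpha$ be
the Bott--Chern class of a smooth closed real $(1,1)$-form $\theta$. We
say that $\alpha$ is \emph{big on} an irreducible analytic subset
$W\subset X$ if, on some smooth dense Zariski open subset of $W$, there
is a smooth function $\psi$, bounded above, with
$\theta+dd^c\psi\ge\eps\gamma$ for some $\eps>0$.
\end{definition}

This does not depend on $\theta$ or $\gamma$, and it always holds if
$W$ is a point. The next lemma is the gluing argument of \cite{Pau98}
and \cite[Prop.~3.3]{DP04}. Note that $X$ is not assumed to be
K\"ahler.

\begin{lemma}\label{lem:glue}
If $\alpha$ is big on every irreducible analytic subset of $X$, then it
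is a K\"ahler class.
\end{lemma}

\begin{proof}
We show by Noetherian induction that every analytic subset $V\subset X$
has a neighborhood with a smooth function $u$ satisfying
$\theta+dd^cu>0$. Write $V=W\cup V'$, where $W$ is an irreducible
component and $V'$ is the union of the others. Let $\psi$ be as in the
definition, defined on $W\setminus N$ for an analytic subset
$N\subsetneq W$ containing $W\cap V'$. Add to $\psi$ a small multiple
of a quasi-psh function on $X$ with logarithmic poles exactly along $N$
\cite[Lem.~2.1]{DP04}. Then $\psi\to-\infty$ along $N$.

By induction we have a function $u_0$ near the closure of a
neighborhood $\Omega$ of $N\cup V'$. Subtracting a constant, we can
assume that $u_0<\psi-1$ on $W\cap\partial\Omega$. Take the regularized
maximum of $\psi$ and $u_0$ on $W\cap\Omega$, and $\psi$ on the rest of
$W$. This function equals $u_0$ near $N$. So it extends to a smooth
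function $u_1$ on $X$ which equals $u_0$ near $N\cup V'$. The form
$\theta+dd^cu_1$ is positive near $N\cup V'$, and is positive on the
tangent spaces of $W\setminus N$.

Let $F=\sum_i\chi_i\sum_j|f_{ij}|^2$, where $\chi_i$ is a partition of
unity and the $f_{ij}$ are local generators of the ideal of $V$. Then
$dd^cF$ is semipositive at the points of $V$, and positive in the
normal directions at its smooth points. So $u=u_1+kF$ works for
$k\gg0$.
\end{proof}

The following lemma is Chiose's argument \cite{Chi16}, with the
constant recorded.

\begin{lemma}\label{lem:chiose}
Let $Z$ be a connected compact K\"ahler manifold of dimension $d\ge1$,
and let $\gamma$ be a Hermitian form with $m(Z,\gamma)\le M$. Let
$\theta\le\frac12\gamma$ be a smooth closed real $(1,1)$-form whose
class is nef, with $\int_Z\theta^d\ge v>0$. Then there is a quasi-psh
function $\varphi$ with
\[
 \theta+dd^c\varphi\ge\eps\gamma,\qquad \eps=\frac{v}{d\,2^dM}.
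\]
\end{lemma}

\begin{proof}
By Lamari's duality \cite[Lem.~3.3]{Lam99}, it suffices to show that
$\int\theta\wedge G\ge\eps$ for every smooth strictly positive
$(d-1,d-1)$-form $G$ with $dd^cG=0$ and $\int\gamma\wedge G=1$. Let
$\omega_0\le\frac12\gamma$ be a K\"ahler form, and put
$v'=\int(\theta+\omega_0)^d\ge v$. By Yau's theorem \cite{Yau78}, there
is a K\"ahler form $\omega=\theta+\omega_0+dd^cu$ with
$\omega^d=v'\,\gamma\wedge G$. Diagonalizing $\gamma$ with respect to
$\omega$ gives the pointwise inequality of densities
\[
 (\omega\wedge G)\cdot(\omega^{d-1}\wedge\gamma)\ \ge\
 \tfrac1d\,(\gamma\wedge G)\cdot\omega^d
 =\tfrac{v'}d\,(\gamma\wedge G)^2 .
\]
By the Cauchy--Schwarz inequality,
$\int\omega\wedge G\cdot\int\omega^{d-1}\wedge\gamma\ge v/d$. Since
$\omega\le\gamma+dd^cu$, the second factor is at most $2^dM$ by
\eqref{eq:mixed}. Thus $\int(\theta+\omega_0)\wedge G\ge\eps$. Now
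scale $\omega_0$ to zero.
\end{proof}

Next, we bound the singularities of a K\"ahler current. The method is
that of the self-intersection inequality of \cite{Dem92}, with the mass
taking the place of intersection numbers.

\begin{proposition}\label{prop:poles}
Let $(Z,\gamma)$ be a connected compact Hermitian manifold of dimension
$d\ge1$ which satisfies \eqref{eq:curv} and $m(Z,\gamma)\le M$. Let
$\theta\le\frac12\gamma$ be a smooth closed real $(1,1)$-form, and
suppose that $\theta+dd^c\varphi\ge\eps\gamma$ with $\varphi$ quasi-psh
and $\eps>0$. Then there is a function $\psi$ with analytic
singularities such that
\begin{enumerate}
\item $\theta+dd^c\psi\ge\frac\eps2\gamma$, and
\item every irreducible analytic subset of $\Sing\psi$ lies in an
irreducible analytic subset $V\subsetneq Z$ with $\vol V\le D$.
\end{enumerate}
The constant $D$ depends only on $d$, $A$, $M$ and $\eps$.
\end{proposition}

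\begin{proof}
Put $\delta=\min\{1,\eps/(4(d+1)A)\}$ and $E^j=E_{j\delta}(\varphi)$.
For $1\le j\le d+1$, Theorem~\ref{thm:reg} gives a function $\psi_j$
with analytic singularities satisfying (1) and
\[
 \Sing\psi_j\subset E^j,\qquad
 \nu(\psi_j,x)\ge\delta/2\quad\text{for }x\in E^{j+1}.
\]
We take $\psi=\psi_{d+1}$. Given an irreducible $W\subset\Sing\psi$,
choose irreducible components $V_j$ of $E^j$ with
$W\subset V_{d+1}\subset V_d\subset\dots\subset V_1$. Their dimensions
lie between $0$ and $d-1$, so $V_j=V_{j+1}$ for some $j$. Call this set
$V$, and let $p$ be its codimension.

Let $u_k$ be the regularized maximum of $\psi_j$ and $-k$. These
functions are smooth, decrease to $\psi_j$, and satisfy
$\frac12\gamma+dd^cu_k\ge0$. Let $x\in V$ lie on no other component of
$E^j$. Near $x$, choose a closed form $\beta$ with
$\frac12\gamma\le\beta\le\gamma$. There $\psi_j$ is locally bounded
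outside of a set of codimension $p$. By \cite[Ch.~III, \S4,
\S7]{Dem12}, the current $(\beta+dd^c\psi_j)^p$ is defined, is the weak
limit of the forms $(\beta+dd^cu_k)^p$, and has Lelong numbers at least
$(\delta/2)^p$ along $V$. So it dominates $(\delta/2)^p[V]$. The points
$x$ considered fill $V$ up to a set of measure zero. Using a partition
of unity and \eqref{eq:mixed}, we obtain
\[
 (\delta/2)^p\vol V\le\liminf_{k\to\infty}
 \int_Z(\gamma+dd^cu_k)^p\wedge\gamma^{d-p}\le2^dM .
\]
So we can take $D=(4/\delta)^dM$.
\end{proof}

\section{Cycles of bounded volume}\label{sec:cycles}

From here through Theorem~\ref{thm:finite}, $\pi\colon X\to S$ is a
family of class $\cT$ over a connected manifold, with $n$-dimensional
fibers in class $\cC$. Fix a Hermitian form $\gamma_X$ on $X$.

The fibers satisfy the $\partial\bar\partial$-lemma, so their Hodge
numbers are constant. The spaces $H^{1,1}(X_t,\R)$ form a smooth vector
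bundle $\cH\to S$, on which we fix a norm. By \cite{KS60}, the
Bott--Chern harmonic representative $\theta_\alpha$ depends smoothly on
$\alpha\in\cH$. In particular, the K\"ahler classes form an open subset
of $\cH$. We call a point of its closure a \emph{limit of K\"ahler
classes}. Such a class need not be nef.

Call a connected open set $U\subset S$ \emph{admissible} if it is
relatively compact in an open set over which $X$ is the image of a
tamed manifold under a proper map. Fix such a $U$. Let $\cB\to U$ be
the relative Barlet space \cite{Bar75} of nonzero effective cycles of
positive dimension in the fibers of $\pi$. We write $V_\tau$ for the
cycle corresponding to $\tau\in\cB$. The volume is a continuous
function on $\cB$. By Bishop's theorem, for a compact set $Q\subset U$
and $C>0$, the set $\cB(Q,C)$ of cycles over $Q$ of volume at most $C$
is compact. The following argument is Fujiki's \cite{Fuj78}, with a
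taming form in place of a K\"ahler form.

\begin{lemma}\label{lem:proper}
Every irreducible analytic subset $T\subset\cB$ is proper over $U$.
\end{lemma}

\begin{proof}
It suffices to bound the volume on a dense subset of $T$. Let
$q\colon Y\to X_U$ be as in the definition, with
$q^*\gamma_X\le\sigma^{1,1}$. The support of the universal cycle over
$T$ has finitely many components $\mathcal V$ dominating $T$, each with
a generically constant multiplicity. For each one, choose an irreducible
$\mathcal W\subset Y\times_UT$ mapping onto it, of relative dimension
$k$ over $T$. A resolution of $\mathcal W$ is a smooth fibration over a
connected dense Zariski open subset of $T$. So
$\int_{\mathcal W_\tau}\sigma^k$ is independent of a general $\tau$. By
\eqref{eq:tame} and \eqref{eq:image}, this bounds the volume of
$\mathcal V_\tau=q(\mathcal W_\tau)$.
\end{proof}

By Remmert's theorem, the image of $T$ is either a proper analytic
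subset of $U$ or all of $U$. In the second case, we say that $T$ is
\emph{dominant}.

\begin{lemma}\label{lem:model}
Let $T$ be dominant. There are a resolution $\widetilde T\to T$, a map
of manifolds $g\colon Z\to\widetilde T$ of class $\cT$, a map
$\mu\colon Z\to X$ over $S$, a holomorphic vector bundle $F$ on $Z$, and
a dense Zariski open subset $T^\circ\subset T$, such that over
$T^\circ$:
\begin{enumerate}
\item $\widetilde T\to T$ is an isomorphism, and $T\to U$ is a
submersion;
\item $g$ is a submersion, and $\mu$ restricts to a projective
bimeromorphic morphism from $Z_\tau$ onto the support of $V_\tau$;
\item $F$ is the relative tangent bundle of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any resolution $\widetilde T$, pull back the support of the
universal cycle, and let $Z_1$ be a resolution of the components which
dominate $\widetilde T$. Where $Z_1\to\widetilde T$ is a submersion,
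the tangent spaces to its fibers define a section of a Grassmann bundle
over $Z_1$. Let $Z$ be a resolution of the closure of this section, and
let $F$ be the pullback of the tautological subbundle. We use
resolutions which are locally projective, and are isomorphisms over the
smooth locus. Then (1)--(3) hold by generic smoothness, and $g$ is of
class $\cT$ by Lemma~\ref{lem:stable}.
\end{proof}

\begin{definition}\label{def:sigma}
Given $Q$ and $C$, we define a proper analytic subset
$\Sigma(Q,C)\subset U$ as follows. Begin with the finite list of the
irreducible components of $\cB$ which meet $\cB(Q,C)$. If $T$ is on the
list and is dominant, then choose the data of Lemma~\ref{lem:model},
and append the irreducible components of $T\setminus T^\circ$ which
meet $\cB(Q,C)$. The dimensions drop, so the resulting list is finite.
Let $\Sigma(Q,C)$ be the union of the images of its non-dominant
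members.
\end{definition}

By construction, every cycle of volume at most $C$ over a point of
$Q\setminus\Sigma(Q,C)$ lies in $T^\circ$ for some dominant $T$ on the
list.

\begin{proposition}\label{prop:step}
Given $Q$, $C$ and $R,v>0$, there is a constant $C'$ with the following
property. Let $t\in Q\setminus\Sigma(Q,C)$, and let $\alpha\in\cH_t$ be
a limit of K\"ahler classes with $\|\alpha\|\le R$. Let
$W\subset V\subset X_t$ be irreducible analytic subsets such that
$\alpha$ is not big on $W$, and
\[
 \vol V\le C,\qquad \int_V\alpha^{\dim V}\ge v .
\]
Then there is an irreducible analytic subset $V'$ with
$W\subset V'\subsetneq V$ and $\vol V'\le C'$.
\end{proposition}

\begin{proof}
Put $d=\dim V\ge\dim W\ge1$. We have $V=V_\tau$ with $\tau\in T^\circ$,
for one of finitely many dominant $T$. So we can fix $T$. By
Lemma~\ref{lem:proper}, the preimage of $Q$ in $\widetilde T$ has a
compact neighborhood $P$. Choose a Hermitian form $\gamma$ on $Z$ which
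is so large that, on the fibers over $P$,
\[
 \mu^*\gamma_X\le\gamma,\qquad
 \mu^*\theta_{\alpha'}\le\tfrac12\gamma
 \quad\text{whenever }\|\alpha'\|\le R+1 .
\]
By Lemma~\ref{lem:mass}, the fibers over $P\cap T^\circ$ have mass at
most some $M$. Restricting a fixed metric on $F$, we see that they
satisfy \eqref{eq:curv} with a common constant $A$. Neither constant
depends on how close $\tau$ is to the boundary of $T^\circ$.

Let $\alpha_j\in\cH_{t_j}$ be K\"ahler classes converging to $\alpha$.
Since $T^\circ\to U$ is a submersion, there are points $\tau_j\to\tau$
over $t_j$. The manifold $Z_\tau$ is connected because $V$ is
irreducible, so $Z_{\tau_j}$ is connected too. It is K\"ahler, being
projective over $X_{t_j}$. The class $\mu^*\alpha_j$ is nef on it, with
top self-intersection at least $v/2$ for $j\gg0$. By
Lemma~\ref{lem:chiose}, there are functions $\varphi_j$ on $Z_{\tau_j}$
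with
\[
 \mu^*\theta_{\alpha_j}+dd^c\varphi_j\ge\eps\gamma,\qquad
 \sup\varphi_j=0,\qquad \eps=\frac v{d\,2^{d+1}M}.
\]
Cover $Z_\tau$ by charts in which $g$ is a projection. By the
compactness theorem for quasi-psh functions and the connectedness of
$Z_\tau$, a subsequence of the $\varphi_j$ converges in $L^1_{\rm loc}$
in these charts. The limit is a quasi-psh function $\varphi$ on
$Z_\tau$ with $\mu^*\theta_\alpha+dd^c\varphi\ge\eps\gamma$.
Let $\psi$ and $D$ be given by Proposition~\ref{prop:poles}.

Choose an irreducible $\widetilde W\subset Z_\tau$ mapping onto $W$. We
claim that $\widetilde W\subset\Sing\psi$. Suppose not. The function
$\psi$ is strictly plurisubharmonic along the fibers of $\mu$. So by
the maximum principle, every positive-dimensional component of such a
fiber lies in $\Sing\psi$. Thus $\widetilde W\to W$ is generically
finite. Over a smooth dense Zariski open subset of $W$, it is an
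unramified cover disjoint from $\Sing\psi$. The average of $\psi$ over
the sheets shows that $\alpha$ is big on $W$, a contradiction.

Hence $\widetilde W$ lies in an irreducible
$\widetilde V\subsetneq Z_\tau$ of volume at most $D$. Its image
$V'=\mu(\widetilde V)$ contains $W$ and has dimension less than $d$.
Its volume is bounded by \eqref{eq:image}, applied on $g^{-1}(P)$.
\end{proof}

\section{The K\"ahler locus}\label{sec:locus}

Cover $S$ by countably many compact sets $Q$, each lying in a chosen
admissible open set. We call $t\in S$ \emph{very general} if it lies in
none of the sets $\Sigma(Q,C)$, for $C$ a positive integer. The other
points form a countable union of submanifolds of real codimension at
least two.

Following \cite[\S5]{DP04}, we equip $\cH$ with the $(1,1)$-part of the
Gauss--Manin connection. So a class $\alpha(s)$ is parallel along a
path if its Gauss--Manin derivative $\dot\alpha$ lies in
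$H^{2,0}\oplus H^{0,2}$. If $V(s)$ is a continuous family of $d$-cycles
over this path, then its homology class is constant, and
\begin{equation}\label{eq:parallel}
 \frac d{ds}\int_{V(s)}\alpha(s)^d
 =d\int_{V(s)}\dot\alpha\cdot\alpha^{d-1}=0
\end{equation}
for reasons of type.

\begin{proposition}\label{prop:transport}
Parallel transport along any piecewise smooth path with very general
endpoints takes K\"ahler classes to K\"ahler classes.
\end{proposition}

\begin{proof}
First suppose that all points of the path are very general. If the
statement fails, let $s_0$ be the first time at which $\alpha(s_0)$ is
not K\"ahler. It is a limit of K\"ahler classes. By
Lemma~\ref{lem:glue}, it is not big on some irreducible $W$. The cycle
$W$ lies in some $T^\circ$, and $T^\circ\to U$ is a submersion. So $W$
deforms along the path near $s_0$, and
$\int_W\alpha(s_0)^{\dim W}>0$ by \eqref{eq:parallel}. Now
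Proposition~\ref{prop:step} with $V=W$ gives $W\subset V'\subsetneq W$,
which is absurd.

By transversality, any path is a $C^1$ limit of paths of this kind with
the same endpoints. So the transport maps the K\"ahler cone into the
closure of the K\"ahler cone. It is a linear isomorphism, and these
cones are open and convex. The statement follows.
\end{proof}

\begin{definition}
The \emph{generic K\"ahler cone} $\cK\subset\cH$ is the set of all
parallel transports of K\"ahler classes on very general fibers.
\end{definition}

Radial transport in a coordinate ball identifies $\cK$ with a product,
so $\cK$ is open in $\cH$. For very general $t$, the fiber $\cK_t$ is
the K\"ahler cone of $X_t$ by Proposition~\ref{prop:transport}. It
follows that every point of $\cK$ is a limit of K\"ahler classes. If one
fiber of $\pi$ is K\"ahler, then so is a nearby very general fiber, and
$\cK_t\ne\emptyset$ for all $t\in S$.

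\begin{theorem}\label{thm:finite}
Let $\cA\subset\cK$ be a compact set lying over an admissible open set
$U$. Then there is a proper analytic subset $\Sigma\subset U$ such that
every class in $\cA$ lying over $U\setminus\Sigma$ is K\"ahler.
\end{theorem}

\begin{proof}
Let $Q$ be the image of $\cA$, and let $R$ bound the norm on $\cA$.

Suppose that $\alpha\in\cK_t$, and that $V$ is a $d$-cycle on $X_t$
lying in a dominant component of $\cB$. Then $\int_V\alpha^d>0$.
Indeed, join $V$, within this component, to a cycle over a very general
point. The transport of $\alpha$ to that point is K\"ahler, and
\eqref{eq:parallel} applies. The pairs $(\alpha,V)$ as above with
$\alpha\in\cA$ and $\vol V\le C$ form a compact set. So on this set the
integral is at least some $v(C)>0$.

Let $C_0$ bound the volumes of the fibers $X_t$ for $t\in Q$. Define
$C_{i+1}$ to be the constant that Proposition~\ref{prop:step} assigns
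to $Q$, $C_i$, $R$ and $v(C_i)$. Put
\[
 \Sigma=\Sigma(Q,C_0)\cup\dots\cup\Sigma(Q,C_{n-1}).
\]
Suppose that $\alpha\in\cA$ lies over $t\notin\Sigma$ and is not
K\"ahler. By Lemma~\ref{lem:glue}, it is not big on some irreducible
$W\subset X_t$, and $\dim W\ge1$. For $i<n$, every cycle on $X_t$ of
volume at most $C_i$ lies in a dominant component, so the bound
$v(C_i)$ holds for it. Applying Proposition~\ref{prop:step} repeatedly,
we get irreducible analytic sets
\[
 X_t=V_0\supsetneq V_1\supsetneq\dots\supsetneq V_n\supset W,
 \qquad \vol V_i\le C_i .
\]
But then $\dim W\le\dim V_n\le0$, a contradiction.
\end{proof}

\begin{example}
For the Kuranishi family of a K3 surface, $\cK_t$ is the positive cone.
It contains non-K\"ahler classes whenever $X_t$ contains a smooth
rational curve, and this happens on a dense subset of the base. So the
compactness of $\cA$ cannot be dropped. In this case,
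Theorem~\ref{thm:finite} reflects the classical local finiteness of the
hyperplanes orthogonal to the $(-2)$-classes, cf.~\cite{BR75}.
\end{example}

\begin{theorem}\label{thm:open}
Let $\pi\colon X\to S$ be a family of class $\cT$ over a complex space,
with fibers in class $\cC$.
\begin{enumerate}
\item The set $\{t\in S: X_t\text{ is not K\"ahler}\}$ is analytic.
\item If $\alpha$ is a section of $R^2\pi_*\R$ which is of type $(1,1)$
on every fiber, then the set
$\{t\in S:\alpha_t\text{ is not a K\"ahler class}\}$ is analytic.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $N$ be the set in question. The hypotheses are preserved by base
change, by Lemma~\ref{lem:stable}. We argue by induction on $\dim S$,
the case of dimension zero being trivial. By resolution of
singularities and Remmert's theorem, we can assume that $S$ is a
connected manifold. We can also assume that $N\ne S$.

In case (1), every point of $S$ has a neighborhood with a continuous
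section $\alpha$ of $\cK$, since $\cK$ is open and has nonempty fibers.
In case (2), the given section $\alpha$ is parallel, and it is K\"ahler
on a nonempty open set. So it is a section of $\cK$. In both cases,
apply Theorem~\ref{thm:finite} to the image under $\alpha$ of a small
closed ball. We find that, near any point of $S$, the set $N$ lies in a
nowhere dense analytic subset $\Sigma$. By induction, $N$ is analytic
in $\Sigma$.
\end{proof}

Part (2) is the transcendental counterpart of the openness of
ampleness. From part (1) and Example~\ref{exa:T}, we obtain:

\begin{corollary}\label{cor:fujiki}
Let $\pi\colon X\to S$ be a family over a manifold. Suppose that $\pi$
is a morphism in class $\cC$, or that, locally on $S$, it is
bimeromorphic over $S$ to a family of K\"ahler manifolds. Then the set
of K\"ahler fibers is Zariski open in $S$.
\end{corollary}

In the next theorem, only one fiber is subject to a hypothesis. The use
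of closed holomorphic $1$-forms in deformations in the large follows
Catanese \cite{Cat04}.

\begin{theorem}\label{thm:albanese}
Let $\pi\colon X\to S$ be any family over a connected manifold. Suppose
that one fiber is a K\"ahler manifold whose Albanese map is generically
finite onto its image. Then all fibers lie in class $\cC$, and the
non-K\"ahler fibers are parameterized by a proper analytic subset
of~$S$.
\end{theorem}

\begin{proof}
Let $L_t$ be the space of closed holomorphic $1$-forms on $X_t$. The map
$L_t\oplus\overline{L_t}\to H^1(X_t,\C)$ is injective, because a
pluriharmonic function on $X_t$ is constant. So $\dim L_t\le b_1/2$,
with equality on the nonempty open set of K\"ahler fibers. By Grauert's
direct image theorem, the spaces $H^0(X_t,\Omega^p)$ are the fibers of a
linear space over $S$, and $L_t$ is the fiber of the kernel of the
relative differential between two of these. So $\dim L_t$ is upper
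semicontinuous in the Zariski topology. Hence it equals $b_1/2$
everywhere, and the $L_t$ form a holomorphic vector bundle.

It follows that the periods form a lattice in each $L_t^*$, and the
quotients form a family of complex tori $J\to S$. Over a ball
$U\subset S$ on which $\pi$ has a section, integration along the fibers
defines a holomorphic map $a\colon X_U\to J_U$. The points of $X$ at
which $L_t$ spans the relative cotangent space form a Zariski open
subset. It is nonempty by hypothesis, and so it is dense. Thus $a$ is
generically finite onto its image, for every such $U$.

By Example~\ref{exa:T}(1) and Lemma~\ref{lem:stable}(2), $\pi$ is of
class $\cT$. By the proof of that lemma, each $X_t$ is the image of a
compact space which is projective over the torus $J_t$. So $X_t$ lies
in class $\cC$, and Theorem~\ref{thm:open} applies.
\end{proof}

\begin{remark}\label{rem:general}
For a general family with a K\"ahler fiber, our argument has two
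inputs that we have not established. The first is that the fibers lie
in class $\cC$. It is used only for the bundle $\cH$ and its
connection. The second is the class $\cT$ condition. It is used only
for the bound on the mass in Lemma~\ref{lem:mass} and for the
properness in Lemma~\ref{lem:proper}.

We expect that every family over a connected manifold with one
K\"ahler fiber satisfies both conditions. When some line bundle on $X$
is ample on one fiber, they follow from the direct image theorem and
the Chow lemma. What is missing in general is a replacement for the
base ideal of this line bundle.
\end{remark}

\begin{thebibliography}{Dem92}

\bibitem[Bar75]{Bar75}
D.~Barlet, \emph{Espace analytique r\'eduit des cycles analytiques
complexes compacts d'un espace analytique complexe de dimension finie},
Fonctions de plusieurs variables complexes II, Lecture Notes in Math.,
vol.~482, Springer, 1975, pp.~1--158.

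\bibitem[BR75]{BR75}
D.~Burns, Jr. and M.~Rapoport, \emph{On the Torelli problem for
k\"ahlerian K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{8}
(1975), 235--273.

\bibitem[Cat04]{Cat04}
F.~Catanese, \emph{Deformation in the large of some complex manifolds,
I}, Ann. Mat. Pura Appl. (4) \textbf{183} (2004), 261--289.

\bibitem[Chi16]{Chi16}
I.~Chiose, \emph{The K\"ahler rank of compact complex manifolds},
J. Geom. Anal. \textbf{26} (2016), 603--615.

\bibitem[Dem92]{Dem92}
J.-P. Demailly, \emph{Regularization of closed positive currents and
intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[Dem07]{Dem07}
J.-P. Demailly, \emph{K\"ahler manifolds and transcendental techniques
in algebraic geometry}, International Congress of Mathematicians
(Madrid, 2006), vol.~I, Eur. Math. Soc., 2007, pp.~153--186.

\bibitem[Dem12]{Dem12}
J.-P. Demailly, \emph{Complex analytic and differential geometry},
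online book, 2012.

\bibitem[DP04]{DP04}
J.-P. Demailly and M.~P\u aun, \emph{Numerical characterization of the
K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. (2)
\textbf{159} (2004), 1247--1274.

\bibitem[DiP21]{DiP21}
S.~Dinew and D.~Popovici, \emph{A generalised volume invariant for
Aeppli cohomology classes of Hermitian-symplectic metrics}, Adv. Math.
\textbf{393} (2021).

\bibitem[Fuj78]{Fuj78}
A.~Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler
spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978), 1--52.

\bibitem[GL22]{GL22}
V.~Guedj and C.~H. Lu, \emph{Quasi-plurisubharmonic envelopes 2: bounds
on Monge--Amp\`ere volumes}, Algebr. Geom. \textbf{9} (2022), 688--713.

\bibitem[Hir62]{Hir62}
H.~Hironaka, \emph{An example of a non-K\"ahlerian complex-analytic
deformation of K\"ahlerian complex structures}, Ann. of Math. (2)
\textbf{75} (1962), 190--208.

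\bibitem[Hir75]{Hir75}
H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry},
Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[KS60]{KS60}
K.~Kodaira and D.~C. Spencer, \emph{On deformations of complex analytic
structures, III. Stability theorems for complex structures}, Ann. of
Math. (2) \textbf{71} (1960), 43--76.

\bibitem[Kol22]{Kol22}
J.~Koll\'ar, \emph{Seshadri's criterion and openness of ampleness},
Proc. Indian Acad. Sci. Math. Sci. \textbf{132} (2022).

\bibitem[Lam99]{Lam99}
A.~Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann.
Inst. Fourier (Grenoble) \textbf{49} (1999), 263--285.

\bibitem[Li26]{Li26}
M.-L. Li, \emph{Smooth limits of compact K\"ahler manifolds with
vanishing first Chern class, I}, arXiv:2611.11925 (2026).

\bibitem[LS26]{LS26}
K.~Liu and Y.~Shen, \emph{Families of compact complex manifolds with a
K\"ahler fibre}, arXiv:2612.03350 (2026).

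\bibitem[P\u au98]{Pau98}
M.~P\u aun, \emph{Sur l'effectivit\'e num\'erique des images inverses de
fibr\'es en droites}, Math. Ann. \textbf{310} (1998), 411--421.

\bibitem[ST10]{ST10}
J.~Streets and G.~Tian, \emph{A parabolic flow of pluriclosed metrics},
Int. Math. Res. Not. IMRN (2010), no.~16, 3101--3133.

\bibitem[Yau78]{Yau78}
S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math.
\textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
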